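\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{Sharp maximal inequalities for the Hilbert transform\\ and the Riesz transforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the exact $L^2$ norm of the maximal Hilbert transform and of the maximal Riesz transforms. If $R^r$ is the vector Riesz transform on $\R^d$ truncated at radius $r$, then
\[
\Bigl\|\sup_{r>0}|R^rf|\Bigr\|_2\le 2\|f\|_2,
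\]
and $2$ is optimal in every dimension $d\ge1$. More generally, the truncations obey Doob's inequality
\[
\Bigl\|\sup_{r>0}|R^rf|\Bigr\|_p\le \frac{p}{p-1}\|Rf\|_p,\qquad p\ge2,
\]
again with the optimal constant. We also prove an analytic version of L\'evy's theorem on the Brownian maximum. It shows that the sharp $L^p$ bounds of Pichorides ($1<p<\infty$) and the sharp weak-type bound of Davis hold, with the same constants, for the one-sided maximal function $\sup_r(Hf-H^rf)$. As an application, Os\c{e}kowski's constant $p$ for the maximal function of a martingale transform is shown to be the norm of a maximal singular integral.
\end{abstract}

\section{Introduction}

This paper determines the best constants in several maximal inequalities for truncated singular integrals. All of them turn out to be constants known from martingale theory. We first fix the notation. Let $d\ge1$, $c_d=\Gamma(\frac{d+1}2)\pi^{-(d+1)/2}$ and
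\[
K^r(x)=c_d\frac{x}{|x|^{d+1}}1_{\{|x|>r\}},\qquad x\in\R^d,\ r>0.
\]
The \emph{truncated Riesz transform} is $R^rf=(R_1^rf,\dots,R_d^rf)=K^r*f$, and the Riesz transform $Rf=(R_1f,\dots,R_df)$ is its limit as $r\to0$. The symbol of $R$ is $-i\xi/|\xi|$. For $d=1$ we obtain the Hilbert transform and write $H$ in place of $R$. We will study the maximal functions
\[
R^*f=\sup_{r>0}|R^rf|,\qquad R_j^*f=\sup_{r>0}|R_j^rf|,\qquad R_j^{**}f=\sup_{r,s>0}|R_j^rf-R_j^sf|
\]
and, for real-valued $f$, the one-sided maximal function
\[
R_j^+f=\sup_{r>0}\,(R_jf-R_j^rf).
\]
If $f\in L^p$, $1\le p<\infty$, then $r\mapsto R^rf(x)$ is continuous and vanishes at infinity. Hence the suprema may be taken over rational radii, $R_j^*f\le R_j^{**}f$, and $R_j^+f\ge\max\{R_jf,0\}$ almost everywhere. Functions may be complex-valued unless we say otherwise. We put $p'=p/(p-1)$ and $p^*=\max\{p,p'\}$.

Martingale transforms are the standard probabilistic model for singular integrals, with decreasing radius in the role of increasing time. In this model the maximal problem is solved for $p\ge2$. Burkholder's inequality \cite{Bu84} has the constant $p-1$, Doob's has the constant $p'$, and Os\c{e}kowski \cite{Os} discovered that nothing is lost when the two are multiplied.

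\begin{theorem}[Os\c{e}kowski]\label{thOs}
Let $p\ge2$. If $g$ is a transform of a real martingale $f$ by a deterministic sequence of signs, then
\begin{equation}\label{Os}
\Bigl\|\sup_n|g_n|\Bigr\|_p\le p\,\sup_n\|f_n\|_p,
\end{equation}
and $p$ cannot be replaced by a smaller number.
\end{theorem}

On the analytic side, the operators without the supremum are well understood. Pichorides \cite{Pi} proved that $\|H\|_{L^p\to L^p}=\cot\frac{\pi}{2p^*}$, and $R_j$ has the same norm \cite{IM,BW95}. Davis \cite{Da} showed that the weak-type $(1,1)$ constant of $H$ on real functions is
\[
\kappa=\frac{1+3^{-2}+5^{-2}+\cdots}{1-3^{-2}+5^{-2}-\cdots}=1.34\ldots;
\]
see \cite{BHV} for $R_j$. Much less is known about the maximal operators. The classical route to their boundedness is Cotlar's inequality \cite{Co}, which loses constants, and as far as we know the norm of $H^*$ has not been found for any $p$. Mateu and Verdera \cite{MV} proved that $\|R_j^*f\|_p\le C_{p,d}\|R_jf\|_p$. Kucharski and Wr\'obel \cite{KW} showed that one may take $C_{2,d}=2\cdot10^8$, and dimension-free bounds for all $p$ were obtained in \cite{KWZ,KK}. The smallest constants we are aware of are those of \cite{LMZ}.

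\begin{theorem}[Liu, Melentijevi\'c and Zhu]
If $p\ge2$, then $\|R_j^*f\|_p\le C^{2/p}\|R_jf\|_p$, where $C=15/4$ for $d=1$ and $C=2+1/\sqrt2$ for $d\ge2$.
\end{theorem}

Our first result gives the exact norms on $L^2$.

\begin{theorem}\label{th1}
For any $d\ge1$ and $f\in L^2(\R^d)$,
\begin{equation}\label{main1}
\Bigl\|\Bigl(\sum_{j=1}^d(R_j^{**}f)^2\Bigr)^{1/2}\Bigr\|_2\le2\|f\|_2.
\end{equation}
The constant $2$ is optimal even in the weaker bound $\|R_j^*f\|_2\le2\|f\|_2$ for real $f$. In particular, each of the operators $H^*$, $R_j^*$, $R_j^{**}$ and $R^*$ has norm exactly $2$ on $L^2$.
\end{theorem}

The second result is Doob's inequality for the truncations.

\begin{theorem}\label{th2}
For any $d\ge1$, $2\le p<\infty$ and $f\in L^p(\R^d)$,
\begin{equation}\label{main2}
\|R_j^*f\|_p\le p'\|R_jf\|_p,\qquad \|R^*f\|_p\le p'\|Rf\|_p.
\end{equation}
In both estimates the constant $p'$ is optimal for every $d$.
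\end{theorem}

For Theorem \ref{thOs} the upper bound is immediate and the work lies in the examples. Here it is the other way round, since no form of Doob's theorem is available in advance. The weak-type inequality from which that theorem is usually derived is false for $R_j^*$ and $R_j$ \cite{MV}, and \eqref{main2} itself fails for $p$ close to $1$ (Remark \ref{rem}). Nor is \eqref{main2} a general feature of singular integrals. The truncations of the Beurling--Ahlfors transform $Bf$ are the averages of $Bf$ over discs \cite{MV}. The centered Hardy--Littlewood maximal operator has norm $p'$ on the line \cite{Ma,CHMNW}, but its norm in the plane is strictly larger \cite{CHMNW}.

To motivate the third result, recall L\'evy's theorem: if $Y$ is a Brownian motion started at $0$, then the process $Y_t-\min_{s\le t}Y_s$ has the law of $|Y|$. The function $H^+f$ is the analytic counterpart of $Y_\infty-\min_sY_s$, so one may hope that it satisfies the same sharp inequalities as $|Hf|$. It does.

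\begin{theorem}\label{th3}
For any $d\ge1$, $1<p<\infty$ and real-valued $f\in L^p(\R^d)$,
\begin{equation}\label{main3}
\|R_j^+f\|_p\le\cot\frac{\pi}{2p^*}\,\|f\|_p.
\end{equation}
Furthermore, for any real-valued $f\in L^1(\R)$ and $\lambda>0$,
\begin{equation}\label{main4}
\lambda\,|\{H^+f>\lambda\}|\le\kappa\|f\|_1.
\end{equation}
Both constants are optimal.
\end{theorem}

We will deduce this from a general principle (Corollary \ref{principle}), which transfers to $H^+$ the inequalities for the conjugate function that are proved by means of a superharmonic majorant.

Two questions are left open. We do not find the best constant in \eqref{main2} for $1<p<2$. We also do not find the norm of $H^*$ on $L^p$ for $p\ne2$; for $p>2$, Theorem \ref{th2} places it between $\cot\frac\pi{2p}$ and $p'\cot\frac{\pi}{2p}$.

The upper bounds in Theorems \ref{th1} and \ref{th2} come from a pointwise inequality between convolution kernels, proved in Section \ref{sec2}. We combine it with the classical linearization and $TT^*$ argument of Kolmogorov, Seliverstov and Plessner, which in our situation involves no loss. In Section \ref{sec3} we construct a majorant of $H^+f$ by solving an obstacle problem. An obstacle problem of a different kind was used by Ouyang, Spector and Stockdale \cite{OSS} for the untruncated Riesz transform; the passage from our solution to its gradient resembles Baiocchi's treatment of the dam problem (see \cite{KS}). The inequalities are proved in Section \ref{sec4} and their optimality in Section \ref{sec5}. Section \ref{sec6} contains the analytic version of Theorem \ref{thOs}.

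\section{A kernel inequality}\label{sec2}

We identify $\R^d$ with the boundary of the half-space $\{z\in\R^{d+1}:z_{d+1}>0\}$, whose Poisson kernel is
\[
P(z,t)=c_d\frac{z_{d+1}}{|z-t|^{d+1}},\qquad t\in\R^d.
\]
For $x\in\R^d$, let $\sigma_{x,r}$ be the normalized surface measure on the hemisphere $\{|z-x|=r,\ z_{d+1}>0\}$. This hemisphere has area $r^d/c_d$. Define $\phi_r$ by
\begin{equation}\label{phi}
\phi_r(x-t)=\int P(z,t)\dd\sigma_{x,r}(z).
\end{equation}
Then $\phi_r$ is non-negative and radial, $\int\phi_r=1$, and $\phi_r(x)=r^{-d}\phi_1(x/r)$. In words, $\phi_r*h(x)$ is the average of the Poisson integral of $h$ over the hemisphere.

The factorization in the next lemma is due to \cite{MV,KW}, and the positivity of its kernel was shown in \cite{LMZ}. We give a proof because we need the kernel in the form \eqref{phi}.

\begin{lemma}\label{factor}
If $1<p<\infty$, $f\in L^p(\R^d)$ and $r>0$, then $R^rf=\phi_r*Rf$ almost everywhere.
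\end{lemma}

\begin{proof}
By density we may take $f\in C_c^\infty$. The Poisson integral of $R_jf$ is the conjugate Poisson integral of $f$ (see \cite[Chapter III]{St}), so
\[
\phi_r*R_jf(x)=c_d\iint\frac{z_j-t_j}{|z-t|^{d+1}}f(t)\dd t\dd\sigma_{x,r}(z).
\]
Fubini's theorem applies, since $\int|z-t|^{-d}|f(t)|\dd t\le C\log(2+1/z_{d+1})$. The integrand is even in $z_{d+1}$, so the hemisphere may be replaced by the whole sphere. By Newton's theorem in $\R^{d+1}$, the mean of $(z-t)/|z-t|^{d+1}$ over this sphere equals $(x-t)/|x-t|^{d+1}$ if $|x-t|>r$, and $0$ if $|x-t|<r$.
\end{proof}

The following estimate is the main ingredient of Theorems \ref{th1} and \ref{th2}. Its proof is an identity of Rellich type.

\begin{lemma}\label{key}
For any $r,s>0$ we have
\begin{equation}\label{subadd}
\phi_r*\phi_s\le\phi_r+\phi_s\qquad\text{almost everywhere.}
\end{equation}
\end{lemma}

\begin{proof}
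By Lemma \ref{factor}, $\widehat{K^r}(\xi)=-i\xi|\xi|^{-1}\widehat{\phi_r}(\xi)$. Since $K^r\in L^2$, also $\phi_r\in L^2$, and Plancherel's theorem gives
\begin{equation}\label{planch}
\phi_r*\phi_s(x-y)=\int_{\R^d}K^r(x-t)\cdot K^s(y-t)\dd t.
\end{equation}
Fix $x,y\in\R^d$ with $|x-y|\notin\{r+s,|r-s|\}$, and let $e$ be the last vector of the standard basis of $\R^{d+1}$. Consider the vector fields
\[
A(z)=c_d\frac{z-x}{|z-x|^{d+1}},\qquad A'(z)=c_d\frac{z-y}{|z-y|^{d+1}},
\]
\[
V=(A\cdot e)A'+(A'\cdot e)A-(A\cdot A')e
\]
on the domain $D=\{z:z_{d+1}>0,\ |z-x|>r,\ |z-y|>s\}$. The boundary of $D$ consists of smooth pieces meeting transversally. Both $A$ and $A'$ are gradients of harmonic functions, so
\[
\operatorname{div}V=\partial_eA\cdot A'+\partial_eA'\cdot A-\partial_e(A\cdot A')=0.
\]
Moreover, $|V(z)|=O(|z|^{-2d})$ at infinity. Hence the total flux of $V$ through $\partial D$ is zero.

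On the flat part of $\partial D$ the outer normal is $-e$ and $A\cdot e=A'\cdot e=0$. The flux density is therefore $A\cdot A'$, and the flux is the integral in \eqref{planch}.

On the part lying in the sphere $|z-x|=r$, the outer normal is $-\theta$, where $\theta=(z-x)/r$. There $A=c_dr^{-d}\theta$, so the first and the third terms of $V\cdot\theta$ cancel, and
\[
V\cdot\theta=c_dr^{-d}A'\cdot e=c_dr^{-d}P(z,y).
\]
The other sphere is symmetric. We arrive at
\[
\phi_r*\phi_s(x-y)=\int_{\{|z-y|>s\}}P(z,y)\dd\sigma_{x,r}(z)+\int_{\{|z-x|>r\}}P(z,x)\dd\sigma_{y,s}(z).
\]
Since $P\ge0$, formula \eqref{phi} bounds the right-hand side by $\phi_r(x-y)+\phi_s(x-y)$.
\end{proof}

\begin{cor}\label{contr}
Let $r_1,\dots,r_N>0$, and put $T_0h=h$, $T_kh=\phi_{r_k}*h$. For non-negative functions $g_0,\dots,g_N\in L^2(\R^d)$, the sums $g=\sum_kg_k$ and $G=\sum_kT_kg_k$ satisfy
\begin{equation}\label{Gg}
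\|G-g\|_2\le\|g\|_2.
\end{equation}
\end{cor}

\begin{proof}
The operators $T_k$ are self-adjoint and preserve positivity. We have
\[
\langle T_kg_k,T_lg_l\rangle\le\langle T_kg_k,g_l\rangle+\langle g_k,T_lg_l\rangle.
\]
This is \eqref{subadd} if $k,l\ge1$, and it is obvious if $k=0$ or $l=0$. Summing over $k$ and $l$ gives $\|G\|_2^2\le2\langle G,g\rangle$, which is equivalent to \eqref{Gg}.
\end{proof}

\section{The special majorant}\label{sec3}

In this section $d=1$. We fix $L>0$ and a smooth real function $f$ of period $4L$. Let $\T_L=\R/4L\mathbb Z$ and $\Sigma=\T_L\times(0,L)$. We will construct a pair $(X,Y)$ on $\Sigma$ which behaves like a planar Brownian motion reflected at the real axis: $Y\ge0$, and $X+iY$ is holomorphic wherever $Y>0$.

We use the following standard fact (see \cite[Chapter IV]{KS}). Let $\Omega$ be a bounded planar domain with smooth boundary and let $F$ be bounded. Then the functional $\int_\Omega(\frac12|\nabla w|^2+Fw)$ has a unique minimizer among non-negative $w\in H^1_0(\Omega)$. The minimizer belongs to $W^{2,q}(\Omega)$ for all $q<\infty$, hence to $C^1(\overline\Omega)$, and it satisfies $F-\Delta w\ge0$ and $(F-\Delta w)w=0$ almost everywhere.

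The cylinder $\T_L\times(0,2L)$ is conformally an annulus, so we may apply this fact to it, with $F(x,y)=f'(x)$. By uniqueness, the minimizer $w$ is symmetric about the circle $y=L$. On $\overline\Sigma$ we put
\[
X=f(x)-w_x,\qquad Y=w_y,\qquad \nu=f'(x)-\Delta w,
\]
and we define
\[
\eta(x)=Y(x,0).
\]
The functions $X,Y$ are continuous on $\overline\Sigma$ and belong to $W^{1,4}(\Sigma)$.

\begin{lemma}\label{XY}
We have $X(x,0)=f(x)$, $Y(x,L)=0$ and $Y\ge0$ on $\overline\Sigma$. Furthermore, almost everywhere on $\Sigma$,
\begin{equation}\label{CR}
X_y=-Y_x,\qquad X_x=Y_y+\nu,\qquad \nu\ge0,\qquad \nu Y=0.
\end{equation}
\end{lemma}

\begin{proof}
The boundary values follow from $w(x,0)=0$ and the symmetry of $w$. The first three relations in \eqref{CR} are immediate. At an interior zero, the non-negative $C^1$ function $w$ has vanishing gradient. Thus $Y=0$ on $\Sigma\cap\{w=0\}$, and $\nu w=0$ implies $\nu Y=0$.

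On the open set $\{w>0\}$ we have $\Delta w=f'(x)$, so $Y$ is harmonic there. In particular, $Y$ is harmonic on $\Sigma\cap\{Y<0\}$. Since $w\ge0=w(x,0)$, we have $Y(x,0)\ge0$; also $Y(x,L)=0$. Hence $Y$ vanishes on the boundary of $\Sigma\cap\{Y<0\}$, and this set is empty by the maximum principle.
\end{proof}

The first property of $\eta$ is a pointwise majorization.

\begin{lemma}\label{major}
For any $x\in\R$ and $0<r\le L$,
\begin{equation}\label{maj}
\frac1\pi\int_0^r\frac{f(x-t)-f(x+t)}{t}\dd t\le\eta(x).
\end{equation}
\end{lemma}

\begin{proof}
Regard $X,Y$ as periodic functions on $\R\times[0,L]$, and use polar coordinates $(t,\theta)$ centered at $(x,0)$. By \eqref{CR},
\[
\partial_tY=Y_x\cos\theta+Y_y\sin\theta=-X_y\cos\theta+(X_x-\nu)\sin\theta\le-\frac1t\,\partial_\theta X.
\]
Let $M(t)$ be the mean of $Y$ over the semicircle of radius $t$. The function $M$ is continuous on $[0,L]$ and locally absolutely continuous on $(0,L)$. Integrating over $\theta\in(0,\pi)$, we get
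\[
M'(t)\le-\frac{f(x-t)-f(x+t)}{\pi t}\qquad\text{for almost all }t.
\]
It remains to integrate over $(0,r)$ and to use $M(0)=\eta(x)$ and $M(r)\ge0$.
\end{proof}

The second property is that $(f,\eta)$ acts on superharmonic functions in the same way as a function and the modulus of its conjugate.

\begin{lemma}\label{super}
Let $U=U(a,b)$ be continuous and superharmonic on $\R^2$, and even in $b$. Then
\begin{equation}\label{sup}
\int_{\T_L}U(f(x),\eta(x))\dd x\le\int_{\T_L}U(X(x,L),0)\dd x.
\end{equation}
\end{lemma}

\begin{proof}
Convolving with a radial mollifier, we may assume that $U$ is smooth. Then $\Delta U\le0$ and $U_b(a,0)=0$. Below, the derivatives of $U$ are evaluated at $(X,Y)$. Since $\nu Y=0$, we have $U_b\nu=0$. So, by \eqref{CR}, the left-hand side of \eqref{sup} minus the right-hand side equals
\begin{equation}\label{step1}
-\iint_\Sigma(U_aX_y+U_bY_y)\dd x\dd y=-\iint_\Sigma(U_bX_x-U_aY_x)\dd x\dd y.
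\end{equation}
We claim that
\begin{equation}\label{step2}
-\iint_\Sigma(U_bX_x-U_aY_x)\dd x\dd y=\iint_\Sigma y\,\Delta U\,(X_xY_y-X_yY_x)\dd x\dd y
\end{equation}
for all $X,Y\in W^{1,4}(\Sigma)$ with $Y(\cdot,L)=0$. Both sides are continuous in the $W^{1,4}$ norm, so it is enough to consider smooth $X,Y$ with $Y(\cdot,L)=0$. For these,
\[
\partial_y(U_bX_x-U_aY_x)-\partial_x(U_bX_y-U_aY_y)=\Delta U\,(X_xY_y-X_yY_x).
\]
Multiply by $y$ and integrate by parts over $\Sigma$. There is no boundary term at $y=L$, because $U_b$ and $Y_x$ vanish there. This proves \eqref{step2}.

Finally, \eqref{CR} gives $X_xY_y-X_yY_x=|\nabla Y|^2+\nu Y_y$. The gradient of a Sobolev function vanishes almost everywhere on its zero set, so $\nu Y_y=0$ almost everywhere. Thus the right-hand side of \eqref{step2} is non-positive.
\end{proof}

\begin{cor}\label{principle}
Let $\Phi\colon[0,\infty)\to[0,\infty)$ be non-decreasing and left-continuous, and let $\Psi\colon\R\to[0,\infty)$ be continuous with $\Psi(0)=0$. Suppose that there is a continuous superharmonic function $U$ on $\R^2$, even in the second variable, such that
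\begin{equation}\label{condU}
U(a,b)\ge\Phi(|b|)-\Psi(a)\qquad\text{and}\qquad U(a,0)\le0
\end{equation}
for all $a,b$. Then for every real-valued $f\in C_c^\infty(\R)$,
\[
\int_\R\Phi(H^+f)\dd x\le\int_\R\Psi(f)\dd x.
\]
\end{cor}

\begin{proof}
Let $f$ be supported in $[-L,L]$, and let $\eta$ be constructed from the $4L$-periodization of $f$. For $|x|\le L$ and $r\le L$, the left-hand side of \eqref{maj} equals $Hf(x)-H^rf(x)$. By Lemmas \ref{major} and \ref{super} and by \eqref{condU},
\[
\int_{-L}^L\Phi\Bigl(\sup_{r\le L}(Hf-H^rf)\Bigr)\dd x\le\int_{\T_L}\Phi(\eta)\dd x\le\int_\R\Psi(f)\dd x.
\]
Now let $L\to\infty$ and use monotone convergence.
\end{proof}

\section{The proofs of \eqref{main1}--\eqref{main4}}\label{sec4}

Fix radii $r_1,\dots,r_N$ and let $T_0,\dots,T_N$ be as in Corollary \ref{contr}. For a real function $h\in L^2(\R^d)$ put
\[
m=\max_{0\le k\le N}T_kh,
\]
so that $m\ge h$. Choose a measurable partition $A_0,\dots,A_N$ of $\R^d$ with $m=T_kh$ on $A_k$. Given a measurable set $E$, let $g_k=(m-h)1_{E\cap A_k}\ge0$. In the notation of Corollary \ref{contr}, we have $g=(m-h)1_E$ and
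\begin{equation}\label{lin}
\|g\|_2^2=\sum_k\langle g_k,T_kh-h\rangle=\langle G-g,h\rangle.
\end{equation}

\begin{proof}[Proof of \eqref{main1}]
Take $E=\R^d$. By \eqref{lin} and \eqref{Gg},
\[
\|m-h\|_2\le\|h\|_2.
\]
Let $f$ be real. Apply this bound to $h=\pm R_jf$, use Lemma \ref{factor}, and let the set of radii increase to the positive rationals. We obtain
\[
\Bigl\|\sup_r\,(R_j^rf-R_jf)\Bigr\|_2\le\|R_jf\|_2,\qquad\Bigl\|\sup_s\,(R_jf-R_j^sf)\Bigr\|_2\le\|R_jf\|_2.
\]
The sum of the two suprema is $R_j^{**}f$, so $\|R_j^{**}f\|_2\le2\|R_jf\|_2$. This extends to complex $f$, because $(R_j^{**}f)^2\le(R_j^{**}\re f)^2+(R_j^{**}\im f)^2$. Since $\sum_j\|R_jf\|_2^2=\|f\|_2^2$, the claim follows.
\end{proof}

By Lemma \ref{factor} we have $|R_j^rf|\le\phi_r*|R_jf|$ and $|R^rf|\le\phi_r*|Rf|$. Hence \eqref{main2} is a consequence of the next statement.

\begin{lemma}\label{doob}
If $2\le p<\infty$ and $h\in L^p(\R^d)$ is non-negative, then
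\[
\Bigl\|\sup_{r\in\mathbb Q,\,r>0}\phi_r*h\Bigr\|_p\le p'\|h\|_p.
\]
\end{lemma}

\begin{proof}
By monotone convergence, it suffices to show that $\|m\|_p\le p'\|h\|_p$ when $h\ge0$ is bounded and compactly supported. Then $m\in L^1\cap L^\infty$. Fix $\lambda\ge0$ and take $E=\{m>\lambda\}$. The operators $T_k$ preserve integrals, so $\int(G-g)=0$, and we may replace $h$ by $h-\lambda$ on the right of \eqref{lin}. Outside $E$ we have $g=0$, $G\ge0$ and $h\le m\le\lambda$. Therefore, by \eqref{Gg},
\[
\|g\|_2^2=\int_{\R^d}(G-g)(h-\lambda)\le\int_E(G-g)(h-\lambda)\le\|g\|_2\Bigl(\int_E(h-\lambda)^2\Bigr)^{1/2}.
\]
Thus $\int_E(m-h)^2\le\int_E(h-\lambda)^2$, which can be rewritten as
\begin{equation}\label{level}
\int_{\{m>\lambda\}}(m^2-\lambda^2)\le2\int_{\{m>\lambda\}}(m-\lambda)h.
\end{equation}
This is our substitute for Doob's weak-type inequality. If $p>2$, multiply \eqref{level} by $\lambda^{p-3}$ and integrate over $\lambda>0$. By Tonelli's theorem,
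\[
\frac{2}{p(p-2)}\int m^p\le\frac{2}{(p-1)(p-2)}\int m^{p-1}h,
\]
that is, $\int m^p\le p'\int m^{p-1}h$. For $p=2$ the last inequality is \eqref{level} with $\lambda=0$. H\"older's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of \eqref{main3} and \eqref{main4}]
\emph{Step 1: smooth functions on the line.} We apply Corollary \ref{principle} with two known superharmonic functions.

The first goes back to Pichorides \cite{Pi} and Ess\'en \cite{Es}; see \cite{BW95}. Let $\gamma=\pi/(2p^*)$, and write $|a|=\rho\cos\theta$, $|b|=\rho\sin\theta$ with $0\le\theta\le\pi/2$. Put
\[
U(a,b)=\begin{cases}
-\dfrac{\cos^{p-1}\gamma}{\sin\gamma}\,\rho^p\cos p\theta&\text{if }p\le2,\\[8pt]
\dfrac{\cos^{p-1}\gamma}{\sin\gamma}\,\rho^p\cos\bigl(p(\tfrac\pi2-\theta)\bigr)&\text{if }p>2,\ \theta\ge\frac\pi2-\gamma,\\[8pt]
|b|^p-\cot^p\gamma\,|a|^p&\text{if }p>2,\ \theta<\frac\pi2-\gamma.
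\end{cases}
\]
This function is continuous and superharmonic, and it satisfies \eqref{condU} with $\Phi(b)=b^p$ and $\Psi(a)=\cot^p\gamma\,|a|^p$.

The second comes from the work of Davis \cite{Da}; see \cite{Ch,BW00} or \cite[Section 2.1]{BHV}. Let $\beta$ be a planar Brownian motion started at $a+ib$, and let $\tau=\inf\{t\ge0:|\im\beta_t|\ge1\}$. Then $U(a,b)=1-\kappa\,\E|\re\beta_\tau|$ is continuous, superharmonic and even in $b$. It satisfies $U(0,0)=0$ and \eqref{condU} with $\Phi=1_{(1,\infty)}$ and $\Psi(a)=\kappa|a|$.

By homogeneity, this gives \eqref{main3} and \eqref{main4} for real $f\in C_c^\infty(\R)$.

\emph{Step 2: higher dimensions.} Let $f\in C_c^\infty(\R^d)$, $d\ge2$. In polar coordinates,
\[
R_jf(x)-R_j^rf(x)=c_d\int_{\{\theta\in S^{d-1}:\,\theta_j>0\}}\theta_j\int_0^r\frac{f(x-t\theta)-f(x+t\theta)}{t}\dd t\dd\theta.
\]
Hence $R_j^+f\le\pi c_d\int_{\{\theta_j>0\}}\theta_jH_\theta^+f\dd\theta$, where $H_\theta^+$ is the operator $H^+$ acting along the lines parallel to $\theta$. Since $\pi c_d\int_{\{\theta_j>0\}}\theta_j\dd\theta=1$, Step 1 and Minkowski's inequality yield \eqref{main3}.

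\emph{Step 3: general functions.} Let $f\in L^p$, $1\le p<\infty$, and choose real $f_n\in C_c^\infty$ converging to $f$ in $L^p$. Then $R_j^rf_n\to R_j^rf$ everywhere for each $r$. Also $R_jf_n\to R_jf$ in measure, hence almost everywhere along a subsequence. Along this subsequence, $R_j^+f\le\liminf R_j^+f_n$ almost everywhere, and Fatou's lemma applies.
\end{proof}

\section{Sharpness}\label{sec5}

We embed martingales into $\R^d$ by means of rapidly increasing frequencies. This technique is due to Bourgain \cite{Bo} and was developed in \cite{GMS}. Related embeddings were used for maximal averages in \cite{Ma,CHMNW}.

Let $T$ be a scalar or vector-valued Fourier multiplier operator on $\R^d$. We assume that its symbol $\mu$ is smooth away from $0$, homogeneous of degree $0$, and satisfies $\mu(-\xi)=\overline{\mu(\xi)}$. Fix $1<q<\infty$ and unit vectors $\xi_1,\dots,\xi_N\in\R^d$. Equip $\T^N=(\R/2\pi\mathbb Z)^N$ with the uniform probability measure. Let $u_k=u_k(\theta_1,\dots,\theta_k)$, $1\le k\le N$, be real functions in $L^q$ with mean zero in $\theta_k$. Let $\tilde u_k$ be the conjugate function of $u_k$ in the variable $\theta_k$, and put
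\[
v_k=\re\mu(\xi_k)\,u_k-\im\mu(\xi_k)\,\tilde u_k,\qquad F_k=\sum_{i\le k}u_i,\qquad G_k=\sum_{i\le k}v_i,
\]
with $F_0=G_0=0$. Let $Q=[0,1]^d$.

\begin{lemma}\label{transfer}
There are bounded real functions $f_n$ vanishing outside $Q$, and radii $r_{n,0},\dots,r_{n,N}$, with the following properties as $n\to\infty$.
\begin{itemize}
\item[(i)] $\|f_n\|_1\to\|F_N\|_1$, $\|f_n\|_q\to\|F_N\|_q$ and $\|Tf_n\|_q\to\|G_N\|_q$.
\item[(ii)] Under the Lebesgue measure on $Q$, the vector $(Tf_n,\phi_{r_{n,0}}*Tf_n,\dots,\phi_{r_{n,N}}*Tf_n)$ converges in distribution to $(G_N,G_0,\dots,G_N)$.
\end{itemize}
\end{lemma}

\begin{proof}
Conjugation is bounded on $L^q$. By approximation and a diagonal argument, we may therefore assume that the $u_k$ are trigonometric polynomials. Put
\[
\Theta_n(x)=(n\,\xi_1\cdot x,\ n^2\xi_2\cdot x,\ \dots,\ n^N\xi_N\cdot x),\qquad f_n=1_Q\,F_N\circ\Theta_n,\qquad r_{n,k}=n^{-k-1/2}.
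\]
For any non-zero $l\in\mathbb Z^N$, the frequency $\omega_n=\sum_kl_kn^k\xi_k$ tends to infinity. By the Riemann--Lebesgue lemma, the distribution of $\Theta_n$ on $Q$ converges to the uniform distribution on $\T^N$. So it is enough to prove that
\begin{equation}\label{approx}
\|Tf_n-1_Q\,G_N\circ\Theta_n\|_q\to0,\qquad\|\phi_{r_{n,i}}*(1_Q\,G_N\circ\Theta_n)-1_Q\,G_i\circ\Theta_n\|_q\to0.
\end{equation}

Each character occurring in $u_k$ or $v_k$ gives rise to a function $e_n(x)=1_Q(x)e^{i\omega_n\cdot x}$, where $\omega_n=l_kn^k\xi_k+O(n^{k-1})$ and $l_k\neq0$. The coefficient of this character in $v_k$ is $\mu(l_k\xi_k)$ times its coefficient in $u_k$. By Plancherel's theorem and dominated convergence, $Te_n-\mu(l_k\xi_k)e_n\to0$ in $L^2$. This sequence is bounded in every $L^s$, $1<s<\infty$, so it tends to $0$ in $L^q$. This is the first part of \eqref{approx}.

Next, Minkowski's inequality gives
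\[
\|\phi_r*e_n-\widehat{\phi_1}(r\omega_n)e_n\|_q\le\int\phi_1(t)\,\|1_Q(\cdot-rt)-1_Q\|_q\dd t,
\]
and the right-hand side tends to $0$ with $r$. Finally, $r_{n,i}|\omega_n|$ is of order $n^{k-i-1/2}$. Hence $\widehat{\phi_1}(r_{n,i}\omega_n)$ tends to $1$ if $k\le i$, and to $0$ if $k>i$. This proves the second part.
\end{proof}

We will use the following standard reduction. A real $L^q$ martingale of finite length can be approximated in $L^q$ by martingales adapted to finite $\sigma$-fields. Multiplying such a martingale by an independent random sign and adding the initial term $0$ does not change the distribution of the moduli of its terms. The resulting martingale can be realized on some $\T^N$, with the $k$th difference depending on $\theta_1,\dots,\theta_k$ and having mean zero in $\theta_k$.

\medskip
\emph{The constants in \eqref{main1} and \eqref{main2}.}
Let $1<p<\infty$ and $C<p'$. The constant in Doob's inequality is optimal (see, e.g., \cite{Bu91}). So there is a martingale on some $\T^N$, with differences $w_k$ and partial sums $M_k$, such that $\|\max_k|M_k|\|_p>C\|M_N\|_p$. Apply Lemma \ref{transfer} with $q=p$, $T=R$, $\xi_k=e_j$ and $u_k=-\tilde w_k$. Then $G_k=M_ke_j$. By Lemma \ref{factor} and Fatou's lemma,
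\[
\liminf_n\|R_j^*f_n\|_p\ge\Bigl\|\max_k|M_k|\Bigr\|_p>C\|M_N\|_p=C\lim_n\|Rf_n\|_p.
\]
Since $R_j^*f\le R^*f$ and $|R_jf|\le|Rf|$, neither estimate in \eqref{main2} holds with the constant $C$. For $p=2$ we have $\|Rf_n\|_2=\|f_n\|_2$, so the norm of $R_j^*$ is at least $2$. This completes the proofs of Theorems \ref{th1} and \ref{th2}.

\medskip
\emph{The constants in \eqref{main3} and \eqref{main4}.}
We use a discrete form of Tanaka's formula. Let $\Omega\subset\mathbb C$ be a strip or a convex sector containing $0$. Let $\beta$ be a planar Brownian motion started at $0$, and let $\tau$ be its exit time from $\Omega$. Fix $\delta>0$ and put $\rho(\zeta)=\min\{\delta,\operatorname{dist}(\zeta,\partial\Omega)\}$. Define $\zeta_0=0$ and
\[
\zeta_k=\zeta_{k-1}+\rho(\zeta_{k-1})(\cos\theta_k+is_k\sin\theta_k),
\]
where $s_k=1$ if $\im\zeta_{k-1}\ge0$, and $s_k=-1$ otherwise. The sequence $(\zeta_k)$ has the law of $\beta$ observed at its successive exit times from discs of radius $\rho$. These times increase to $\tau$. Thus $\zeta_N\to\beta_\tau$ in distribution. Moreover, $\|\re\zeta_N\|_p\le\|\re\beta_\tau\|_p$ for $p\ge1$, by optional sampling; the stopped process is uniformly integrable for the domains used below.

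Apply Lemma \ref{transfer} with $T=R_j$, $\xi_k=e_j$ and $u_k=\rho(\zeta_{k-1})\cos\theta_k$. Then $F_N=\re\zeta_N$ and
\[
v_k=\rho(\zeta_{k-1})\sin\theta_k=s_k\im(\zeta_k-\zeta_{k-1}).
\]
Let $i\le N$ be the last index with $|\im\zeta_i|\le\delta$. For $i<k\le N$, the numbers $\im\zeta_{k-1}$ and $\im\zeta_k$ have the same sign, so $v_k=|\im\zeta_k|-|\im\zeta_{k-1}|$. Consequently,
\begin{equation}\label{tanaka}
\max_{0\le k\le N}(G_N-G_k)\ge|\im\zeta_N|-\delta.
\end{equation}

Suppose that \eqref{main3} holds with a constant $C$. By Lemma \ref{transfer} (with $q=p$) and \eqref{tanaka}, we have $\|\im\zeta_N\|_p-\delta\le C\|\re\beta_\tau\|_p$. Letting $N\to\infty$ and then $\delta\to0$, we obtain
\[
\|\im\beta_\tau\|_p\le C\|\re\beta_\tau\|_p.
\]
Take $\Omega=\{|\arg(1+\zeta)|<\alpha\}$ with $\alpha<\pi/(2p)$. In this sector $|1+\zeta|^p\cos p\alpha\le\re(1+\zeta)^p$, with equality on the boundary. Hence the stopped process is bounded in $L^p$, and
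\[
\E|1+\beta_\tau|^p\ge\E\re(1+\beta_\tau)^p=1,\qquad \E|1+\beta_\tau|^p=\frac1{\cos p\alpha}.
\]
To justify the two equalities, note that the same argument with a slightly larger exponent makes the local martingale $\re(1+\beta_{t\wedge\tau})^p$ uniformly integrable. Thus $\|\beta_\tau\|_p\to\infty$ as $\alpha\uparrow\pi/(2p)$. Since $|\im\beta_\tau|=(1+\re\beta_\tau)\tan\alpha$, it follows that $C\ge\tan\frac\pi{2p}$. The rotated sectors $i\Omega$ give $C\ge\cot\frac{\pi}{2p}$ in the same way. The larger of these two numbers is $\cot\frac\pi{2p^*}$.

Suppose now that \eqref{main4} holds with a constant $C$, and take $\Omega=\{|\im\zeta|<1\}$. Lemma \ref{transfer} (with $q=2$) and \eqref{tanaka} give, for $\delta<1/2$,
\[
(1-2\delta)\,\mathbb P(|\im\zeta_N|>1-\delta)\le C\,\E|\re\beta_\tau|=C/\kappa.
\]
The probability tends to $1$ as $N\to\infty$. Letting $\delta\to0$, we get $C\ge\kappa$. Theorem \ref{th3} is proved.

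\begin{remark}\label{rem}
Some restriction on $p$ is necessary in Theorem \ref{th2}, because of a logarithmic effect noticed in \cite{MV}. Let $h$ be the indicator of the unit ball, and let $c$ denote positive constants depending only on $d$. The Poisson integral of $h$ is at least $cz_{d+1}|z|^{-d-1}$ for $|z|\ge2$. The hemisphere of radius $|x|$ centered at $x$ has the origin on its rim. If $2\le2^k\le|x|/2$, then a part of it of area at least $c2^{kd}$ lies in the set $\{2^k\le|z|<2^{k+1},\ z_{d+1}\ge c|z|\}$. Therefore
\[
\phi_{|x|}*h(x)\ge c|x|^{-d}\log|x|,\qquad|x|\ge4.
\]
The range of $R_j$ is dense in $L^p$. So, by Lemma \ref{factor}, the best constant in $\|R_j^*f\|_p\le C\|R_jf\|_p$ is at least $c(p-1)^{-1-1/p}$ for $1<p\le2$. This exceeds $p'$ when $p$ is close to $1$.
\end{remark}

\section{Inequalities for second-order Riesz transforms}\label{sec6}

We end by returning to Theorem \ref{thOs}. Let $p\ge2$ and $d\ge2$. The operator $2R_1R_2$ has norm $p-1$ on $L^p(\R^d)$; the upper bound is proved in \cite{NV,BM} and the lower bound in \cite{GMS}. For $d=2$, put $\mathcal R=R_2+iR_1$ and $\mathcal R^r=R_2^r+iR_1^r$. Then $\mathcal R^2$ is the Beurling--Ahlfors transform $B$, and the equality $\|B\|_{L^p\to L^p}=p-1$, conjectured by Iwaniec, was recently established in \cite{Ag}. If one of the two factors is truncated, these operators reproduce \eqref{Os} exactly.

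\begin{theorem}
Let $2\le p<\infty$. For $d\ge2$ and $f\in L^p(\R^d)$,
\begin{equation}\label{second}
\Bigl\|\sup_{r>0}|2R_1^rR_2f|\Bigr\|_p\le p\|f\|_p.
\end{equation}
For $f\in L^p(\R^2)$,
\begin{equation}\label{beurling}
\Bigl\|\sup_{r>0}|\mathcal R^r\mathcal Rf|\Bigr\|_p\le p\|f\|_p.
\end{equation}
In both inequalities the constant $p$ is optimal.
\end{theorem}

\begin{proof}
By Lemma \ref{factor}, we have $2R_1^rR_2f=\phi_r*(2R_1R_2f)$ and $\mathcal R^r\mathcal Rf=\phi_r*Bf$. Lemma \ref{doob} and the norms quoted above give both estimates with the constant $p'(p-1)=p$.

Let $C<p$. By Theorem \ref{thOs} and the reduction in Section \ref{sec5}, there are martingale differences $u_k$ on some $\T^N$ and deterministic signs $\varepsilon_k$ such that
\[
\Bigl\|\max_{k\le N}\Bigl|\sum_{i\le k}\varepsilon_iu_i\Bigr|\Bigr\|_p>C\Bigl\|\sum_{i\le N}u_i\Bigr\|_p.
\]
The symbol $\mu$ of $T=2R_1R_2$ is real and takes both values $1$ and $-1$ on the unit sphere. Choose $\xi_k$ with $\mu(\xi_k)=\varepsilon_k$, so that $v_k=\varepsilon_ku_k$. By Lemma \ref{transfer} and Fatou's lemma, \eqref{second} with the constant $C$ fails for $f=f_n$ when $n$ is large. For \eqref{beurling}, apply the same argument to $T=R_2^2-R_1^2$, and note that $Tf=\re Bf$ for real $f$.
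\end{proof}

\end{document}
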